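\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Sharp fractional Lieb--Thirring inequalities]{Sharp Lieb--Thirring inequalities for fractional Schr\"odinger operators on the line\\ via reflected matrix flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal Lieb--Thirring constant for $(-\partial^2)^s-V$ on the line is the semiclassical constant for every real $s\geq\frac12$ and every exponent $\gamma\geq2$. For the sum of the squares of the eigenvalues, we show that this happens if and only if $s\geq\frac12$. The bound holds for matrix-valued potentials, and in every dimension for the symbols $\sum_i|p_i|^{2s_i}$ with $s_i\geq\frac12$. It follows from a trace inequality for pairs of Hermitian matrices, which we prove using a flow reflected at the boundary of the cone of positive matrices.
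\end{abstract}

\maketitle

\section{Introduction}

The negative eigenvalues $\lambda_j$ of a Schr\"odinger operator $-\partial^2-V$ on the line, with $V\geq0$, satisfy
\begin{equation}\label{eq:KdV}
\sum_j|\lambda_j|^{3/2}\leq\frac3{16}\int_\R V^2\,dx .
\end{equation}
This comes from a trace formula of the Korteweg--de Vries equation \cite{GGKM74,LT76}, and $\frac3{16}$ is the constant predicted by the Weyl law. More generally, for $s>0$ one considers the Lieb--Thirring inequality \cite{LT76,Dau83}
\begin{equation}\label{eq:LT}
\Tr\big((-\Delta)^s-V\big)_-^\gamma\leq L_{\gamma,d,s}\int_{\R^d}V^{\gamma+\frac d{2s}}\,dx,\qquad V\geq0,
\end{equation}
where $x_\pm=\max(\pm x,0)$ and $L_{\gamma,d,s}$ is the smallest possible constant. It is never smaller than the \emph{semiclassical constant}
\[
L^{\cl}_{\gamma,d,s}=\frac1{(2\pi)^d}\int_{\R^d}\big(1-|p|^{2s}\big)_+^\gamma\,dp ,
\]
and a basic problem is to decide when the two are equal.

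For $s=1$, Aizenman and Lieb \cite{AL78} deduced from \eqref{eq:KdV} that equality holds for $d=1$ and $\gamma\geq\frac32$. Laptev and Weidl \cite{LW00} extended this to all dimensions by working with matrix-valued potentials. On the line, the remaining constants were found by Hundertmark, Lieb and Thomas \cite{HLT98} for $\gamma=\frac12$, by Read and Schulz \cite{RS26} for $\gamma=1$, and in \cite{OAI26} for $\frac12<\gamma<\frac32$.

For $s\neq1$, the determination of $L_{\gamma,d,s}$ is among the open problems in Frank's survey \cite{Fra21}, which records no optimal value. F\"orster and \"Ostensson \cite{FO08} had raised it for integer $s\geq2$, noting that it was open already on the line. Non-sharp estimates can be found in \cite{FHJN21}, and the finite-rank problem is studied in \cite{CY26}.

The closest earlier result is a recent inequality of Kumar and Meka \cite{KM26}, whose counterpart in free probability is due to Hein\"avaara \cite{Hei26}. It states that Hermitian matrices $X=\sum_ix_iP_i$ and $Y=\sum_jy_jQ_j$, written in spectral form, satisfy
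\begin{equation}\label{eq:KM}
\Tr f(X+Y)\leq\sum_{i,j}f(x_i+y_j)\Tr P_iQ_j
\end{equation}
whenever $f''$ is convex. With a limiting argument such as the one in Section \ref{subsec:transfer}, this gives the semiclassical constant for $\gamma\geq3$, and we do not claim that range as new. It gives nothing for $\gamma<3$, since the second derivative of $x_+^\gamma$ is then not convex.

\medskip

Our purpose is to go below $\gamma=3$ for operators of arbitrary real order. In particular, we answer the question on the line completely for the sum of the squares of the eigenvalues.

\begin{thm}[Theorem \ref{thm:constants}]\label{thm:intro-1}
If $s\geq\frac12$ and $\gamma\geq2$, then
\[
L_{\gamma,1,s}=L^{\cl}_{\gamma,1,s}=\frac{\Gamma(\gamma+1)\,\Gamma(1+\frac1{2s})}{\pi\,\Gamma(\gamma+1+\frac1{2s})}.
\]
If $0<s<\frac12$, then $L_{2,1,s}>L^{\cl}_{2,1,s}$. Thus the inequality
\[
\Tr\big((-\partial^2)^s-V\big)_-^2\leq\frac{8s^2}{\pi(2s+1)(4s+1)}\int_\R V^{2+\frac1{2s}}\,dx
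\]
holds for all $V\geq0$ if and only if $s\geq\frac12$.
\end{thm}

The upper bound is proved in Theorem \ref{thm:operator} for matrix-valued potentials and for a class of convex symbols, which includes $\sum_i|p_i|^{2s_i}$ on $\R^d$ when all $s_i\geq\frac12$. The isotropic operator $(-\Delta)^s$ in dimension $d\geq2$ and the exponents $\gamma<2$ are not covered.

The range $s\geq\frac12$ is the one in which the symbol $T(p)=|p|^{2s}$ is convex. In Section \ref{sec:matrix}, we exploit this convexity to prove the following finite-dimensional statement.

\begin{thm}[Theorem \ref{thm:matrix}]\label{thm:intro-2}
Let $T(p)=|p|^{2s}$ with $s\geq\frac12$, or let $T$ be any admissible symbol in the sense of Definition \ref{def:admissible}. For all Hermitian matrices $V$ and $D$ of the same size,
\begin{equation}\label{eq:matrix}
\int_\R\Tr\big(V-T(\tau-D)\big)_+^2\,d\tau\leq\int_\R\Tr\big(V-T(\tau)\big)_+^2\,d\tau .
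\end{equation}
\end{thm}

To prove it, we view $\tau$ as a time and write $T(\tau-D)=A(\tau)+B(\tau)$, where $A$ decreases, $B$ increases and $AB=0$. We replace $V-B(\tau)$ by a larger positive matrix $h(\tau)$, obtained by reflection at the boundary of the positive cone. The integrand in \eqref{eq:matrix} is then bounded by a superposition of terms of two kinds (Proposition \ref{prop:pointwise}). Each of them is controlled by the derivative of a cubic expression in $h$ (Proposition \ref{prop:flux}).

Several ingredients come from earlier work. Truncation at a variable level and the elementary estimate in Lemma \ref{lem:trace}(c) also drive the proof of \eqref{eq:KM} in \cite{KM26}. The reflected flow is an instance of Moreau's sweeping process \cite{Mor77}, and Lemma \ref{lem:truncation} is related to the spectral averaging of Birman and Solomyak \cite{BS75}. We raise the exponent as in \cite{AL78} and the dimension as in \cite{LW00}.

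In Section \ref{sec:LT}, we pass from matrices to operators by a Floquet decomposition. For $s<\frac12$, we show that a small periodic perturbation of a constant potential violates the semiclassical bound. For the relation between periodic potentials and Lieb--Thirring constants when $s=1$, see Frank, Gontier and Lewin \cite{FGL21}.

\section{Preliminaries}

Matrices are Hermitian unless stated otherwise, and scalars are identified with multiples of the identity. We write $X\wedge t=\min(X,t)$, with $X\wedge\infty=X$. Spectral projections are denoted by $\one_{X\leq t}$, $\one_{X>t}$, and so on.

\subsection{Traces of matrix functions}

\begin{lem}\label{lem:trace}
\leavevmode
\begin{enumerate}
\item[(a)] If $X\leq Y$ and $f$ is nondecreasing, then $\Tr f(X)\leq\Tr f(Y)$.
\item[(b)] If $\Phi(t,x)$ is of class $C^1$ and $X_t$ is locally Lipschitz in $t$, then $\Tr\Phi(t,X_t)$ is locally Lipschitz, and almost everywhere
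\[
\frac d{dt}\Tr\Phi(t,X_t)=\Tr(\partial_t\Phi)(t,X_t)+\Tr\big[(\partial_x\Phi)(t,X_t)\,X_t'\big].
\]
\item[(c)] If $Q\geq0$ and $XQ=YQ$, then $\Tr QX_+^2\leq\Tr QX^2=\Tr QY^2$.
\item[(d)] If $f\geq0$ is convex with $f(0)=0$, and the vectors $c_j$ satisfy $\sum_jc_jc_j^*\leq1$, then $\sum_jf(\langle c_j,Xc_j\rangle)\leq\Tr f(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the min-max principle. Part (b) holds for polynomials by cyclicity of the trace, and in general by $C^1$ approximation. For (c), note that $X_+^2\leq X^2$ and $XQX=YQY$. In (d) we have $\|c_j\|\leq1$, so Jensen's inequality gives $f(\langle c_j,Xc_j\rangle)\leq\langle c_j,f(X)c_j\rangle$. It remains to sum over $j$.
\end{proof}

\subsection{Admissible symbols}

\begin{defn}\label{def:admissible}
Let $T:\R\to[0,\infty)$, and put $T_R(p)=T(p)$ and $T_L(p)=T(-p)$ for $p\geq0$. We call $T$ \emph{admissible} if the following conditions hold.
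\begin{enumerate}
\item[(i)] The functions $T_R$ and $T_L$ belong to $C^1([0,\infty))\cap C^3((0,\infty))$, are convex, vanish at $0$, and have positive derivative on $(0,\infty)$.
\item[(ii)] The function $T_L^2\,T_L''/T_L'$ is nondecreasing on $(0,\infty)$.
\end{enumerate}
\end{defn}

For $\sigma\in\{R,L\}$, let $u_\sigma=T_\sigma'\circ T_\sigma^{-1}$ be the slope of $T_\sigma$ as a function of the height. It is positive, nondecreasing and of class $C^2$ on $(0,\infty)$. Since $u_\sigma'\circ T_\sigma=T_\sigma''/T_\sigma'$, condition (ii) says that $t^2u_L'(t)$ is nondecreasing, that is,
\begin{equation}\label{eq:condition}
t\,u_L''(t)+2u_L'(t)\geq0 .
\end{equation}
Let $\omega_\sigma$ be the positive measure on $(0,\infty]$ determined by
\begin{equation}\label{eq:omega}
\omega_\sigma([t,\infty])=\frac1{u_\sigma(t)},\qquad 0<t<\infty .
\end{equation}
It has density $u_\sigma'/u_\sigma^2$ on $(0,\infty)$, and possibly an atom at $\infty$. For $t\in(0,\infty]$ we also set
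\[
\varphi_t(v)=\int_0^t(v-a)_+^2\,da=\tfrac13\big(v_+^3-(v-t)_+^3\big).
\]
Tonelli's theorem and the substitution $a=T_\sigma(p)$ give
\begin{equation}\label{eq:classical}
\int\varphi_t(v)\,d\omega_\sigma(t)=\int_0^\infty(v-a)_+^2\,\frac{da}{u_\sigma(a)}=\int_0^\infty\big(v-T_\sigma(p)\big)_+^2\,dp .
\end{equation}

\begin{ex}\label{ex:power}
Let $T(p)=|p|^\alpha$ with $\alpha\geq1$. Then $u_R(t)=u_L(t)=\alpha t^{1-1/\alpha}$, and $t^2u_L'(t)=(\alpha-1)t^{2-1/\alpha}$ is nondecreasing. Hence $T$ is admissible.
\end{ex}

\section{A trace inequality for pairs of matrices}\label{sec:matrix}

Throughout this section $T$ is an admissible symbol.

\subsection{Comparison of truncations}
In this subsection we fix two matrices $h\geq0$ and $A\geq0$. We write $u=u_L$ and $\omega=\omega_L$, and for $t\in(0,\infty]$ we put
\[
P_t=\one_{A\leq t},\qquad M_t=A\wedge t-h,\qquad N_t=(M_t)_+ .
\]
The next lemma is the only place where condition (ii) of Definition \ref{def:admissible} is used.

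\begin{lem}\label{lem:truncation}
For $0<a\leq r<\infty$, we have
\begin{equation}\label{eq:truncation}
\int_a^ru'(t)\Tr P_tN_t^2\,dt\leq\int_a^ru'(t)\Tr P_tN_r^2\,dt .
\end{equation}
\end{lem}

\begin{proof}
Both sides are continuous in $h$, so we may assume that $h\geq\delta$ for some $\delta>0$. Choose $\chi\in C^1(\R;[0,1])$ with $\chi=1$ on $(-\infty,-\delta]$ and $\chi=0$ on $[0,\infty)$. For $t\in[a,r]$ and $x\in\R$, define
\[
g(t,x)=u'(t)\,x_+^2\,\chi(x-t),\qquad \Phi(t,x)=\int_0^xg(t,y)\,dy,\qquad \Psi=\partial_t\Phi+g .
\]
The function $\Phi$ is nondecreasing in $x$ and vanishes for $x\leq0$. The derivatives of $\chi$ cancel in $\partial_x\Psi=\partial_tg+\partial_xg$, so that
\[
\partial_x\Psi(t,x)=\chi(x-t)\,x_+\big(x\,u''(t)+2u'(t)\big).
\]
This vanishes unless $0<x<t$. For such $x$, by \eqref{eq:condition},
\[
xu''+2u'=\frac xt\,(tu''+2u')+2\Big(1-\frac xt\Big)u'\geq0 .
\]
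Hence $\Psi$ is also nondecreasing in $x$.

We compare the two families
\[
M_t=M_r-(A\wedge r-A\wedge t)\qquad\text{and}\qquad X_t=N_r-(A\wedge r-A\wedge t),\qquad a\leq t\leq r .
\]
They satisfy $M_t\leq X_t$, and both have derivative $1-P_t$ for almost all $t$. If $Y_t$ is either of them, Lemma \ref{lem:trace}(b) gives
\[
\frac d{dt}\Tr\Phi(t,Y_t)=\Tr\Psi(t,Y_t)-\Tr P_t\,g(t,Y_t).
\]
Therefore
\[
\int_a^r\Tr P_t\,g(t,Y_t)\,dt=\Tr\Phi(a,Y_a)+\int_a^r\Tr\Psi(t,Y_t)\,dt-\Tr\Phi(r,Y_r).
\]
The last term is the same for both families, because $X_r=(M_r)_+$ and $\Phi(r,x)=\Phi(r,x_+)$. By Lemma \ref{lem:trace}(a), the other two terms on the right do not decrease when $M$ is replaced by $X$. Thus
\begin{equation}\label{eq:compare}
\int_a^r\Tr P_t\,g(t,M_t)\,dt\leq\int_a^r\Tr P_t\,g(t,X_t)\,dt .
\end{equation}

Since $M_t\leq t-\delta$, we have $g(t,M_t)=u'(t)N_t^2$. On the other hand, $g(t,x)\leq u'(t)x_+^2$ and $X_tP_t=N_rP_t$. Lemma \ref{lem:trace}(c) then gives $\Tr P_t\,g(t,X_t)\leq u'(t)\Tr P_tN_r^2$. So \eqref{eq:compare} implies \eqref{eq:truncation}.
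\end{proof}

\begin{prop}\label{prop:pointwise}
Let $F$ be the orthogonal projection onto $\ker A$, and let $Q_t=u(A)\one_{0<A\leq t}$, extended by zero on $\ker A$. Then
\begin{equation}\label{eq:pointwise}
\Tr(h-A)_+^2\leq\Tr Fh^2+\int\Tr\big[Q_t\,(h-A\wedge t)_+^2\big]\,d\omega(t).
\end{equation}
\end{prop}

\begin{proof}
The case $A=0$ is trivial. Otherwise, let $a$ be the smallest positive eigenvalue of $A$, and fix $\rho>\|A\|$. We first show that
\begin{equation}\label{eq:negative}
\int\Tr Q_rN_r^2\,d\omega(r)\leq\Tr(A-h)_+^2 .
\end{equation}
Put $\nu(t)=\Tr P_tN_t^2$. For $a\leq r\leq\rho$,
\[
\int_a^ru'(t)P_t\,dt=\big(u(r)-u(\max(A,a))\big)P_r\leq u(r)P_r-Q_r .
\]
Hence Lemma \ref{lem:truncation} yields
\begin{equation}\label{eq:each-r}
\Tr Q_rN_r^2\leq u(r)\nu(r)-\int_a^ru'(t)\nu(t)\,dt .
\end{equation}
The integrand in \eqref{eq:negative} vanishes for $r<a$ and is constant for $r\geq\rho$. We may therefore replace $\omega$ by the measure on $[a,\rho]$ with density $u'/u^2$ and an atom of mass $1/u(\rho)$ at $\rho$. This measure gives mass $1/u(t)$ to $[t,\rho]$. Integrating \eqref{eq:each-r} against it, we bound the left side of \eqref{eq:negative} by
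\[
\int_a^\rho\frac{u'(r)}{u(r)}\nu(r)\,dr+\nu(\rho)-\int_a^\rho\frac{u'(t)}{u(t)}\nu(t)\,dt=\nu(\rho)=\Tr(A-h)_+^2 .
\]

Next, $(h-A\wedge t)_+^2=M_t^2-N_t^2$ and $M_tQ_t=(A-h)Q_t$. By Lemma \ref{lem:trace}(c),
\[
\Tr\big[Q_t(h-A\wedge t)_+^2\big]=\Tr Q_t(h-A)^2-\Tr Q_tN_t^2,\qquad \Tr Fh^2=\Tr F(h-A)^2 .
\]
Moreover, $\int Q_t\,d\omega(t)=1-F$ by \eqref{eq:omega}. Using \eqref{eq:negative}, we see that the right side of \eqref{eq:pointwise} is at least $\Tr(h-A)^2-\Tr(A-h)_+^2=\Tr(h-A)_+^2$.
\end{proof}

\subsection{Reflected flows}
We now fix matrices $V\geq0$ and $D$, and define
\[
A(\tau)=T_L\big((D-\tau)_+\big),\qquad B(\tau)=T_R\big((\tau-D)_+\big),\qquad F(\tau)=\one_{D\leq\tau}.
\]
These are functions of $D$, and $A,B$ are locally Lipschitz in $\tau$. We have $T(\tau-D)=A+B$, and $F$ is the projection onto $\ker A$. For $t\in(0,\infty]$, let $Q_t=u_L(A)\one_{0<A\leq t}$ as above. For each $t$, the following identities hold for all but finitely many $\tau$:
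\begin{equation}\label{eq:derivatives}
B'=u_R(B)\one_{B>0}\geq0,\qquad AB'=0,\qquad (A\wedge t)'=-Q_t .
\end{equation}
Together with \eqref{eq:omega}, the first one gives
\begin{equation}\label{eq:F}
F=\int\one_{B\leq t}\,B'\,d\omega_R(t)
\end{equation}
whenever $\tau$ is not an eigenvalue of $D$.

\begin{lem}\label{lem:reflection}
There is a locally Lipschitz matrix function $K$ on $\R$, vanishing for all sufficiently negative $\tau$, such that $h=V-B+K$ satisfies
\[
h\geq0\quad\text{everywhere},\qquad K'\geq0\quad\text{and}\quad hK'=0\quad\text{almost everywhere}.
\]
In particular, $K\geq0$.
\end{lem}

\begin{proof}
Let $\tau_0$ be the smallest eigenvalue of $D$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The map $X\mapsto X_-$ is Lipschitz. So for $\varepsilon>0$ the equation
\[
h_\varepsilon'=-B'+\varepsilon^{-1}(h_\varepsilon)_-,\qquad h_\varepsilon=V\ \text{ on }(-\infty,\tau_0],
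\]
has a global solution. Fix $\tau_1>\tau_0$, and let $c$ be a bound for $\|B'\|_2$ on $[\tau_0,\tau_1]$. On this interval, $y=\|(h_\varepsilon)_-\|_2$ satisfies
\[
\tfrac12(y^2)'=-\Tr(h_\varepsilon)_-h_\varepsilon'\leq cy-\varepsilon^{-1}y^2,\qquad y(\tau_0)=0 .
\]
Hence $y\leq c\varepsilon$. Setting $K_\varepsilon=h_\varepsilon-V+B$, we obtain
\[
K_\varepsilon'=\varepsilon^{-1}(h_\varepsilon)_-\geq0,\qquad \|K_\varepsilon'\|_2\leq c,\qquad \|h_\varepsilon K_\varepsilon'\|_2=\varepsilon^{-1}\|(h_\varepsilon)_-^2\|_2\leq c^2\varepsilon .
\]
Along a suitable sequence $\varepsilon\to0$, on every compact interval $K_\varepsilon$ converges uniformly and $K_\varepsilon'$ converges weakly in $L^2$. The limit $K$ has the stated properties.
\end{proof}

\begin{prop}\label{prop:flux}
Let $h$ be as in Lemma \ref{lem:reflection}. For every $t\in(0,\infty]$,
\[
\textup{(a)}\ \int_\R\Tr\big[\one_{B\leq t}B'\,h^2\big]\,d\tau\leq\Tr\varphi_t(V),\qquad
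\textup{(b)}\ \int_\R\Tr\big[Q_t\,(h-A\wedge t)_+^2\big]\,d\tau\leq\Tr\varphi_t(V).
\]
\end{prop}

\begin{proof}
Since $h'=K'-B'$ and $hK'=0$, we have
\begin{equation}\label{eq:cube}
\tfrac13(\Tr h^3)'=-\Tr B'h^2 .
\end{equation}
As $h\geq0$, and $h=V$ for sufficiently negative $\tau$, this proves (a) for $t=\infty$.

In the remaining cases we choose a matrix function $X\leq h$ and consider
\[
S=\tfrac13\big(\Tr h^3-\Tr X_+^3\big).
\]
It is nonnegative by Lemma \ref{lem:trace}(a). It therefore suffices to check that $S=\Tr\varphi_t(V)$ for sufficiently negative $\tau$, and that $-S'$ is almost everywhere at least the integrand in question.

(a) For $t<\infty$, take $X=h-(t-B)_+$. For sufficiently negative $\tau$ we have $X=V-t$, which gives the required value of $S$. Put $E=\one_{B>t}B'\geq0$. Then $X'=K'-E$ and $XE=hE$. By Lemma \ref{lem:trace}(b) and (c),
\[
\tfrac13(\Tr X_+^3)'=\Tr K'X_+^2-\Tr EX_+^2\geq-\Tr Eh^2 .
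\]
Together with \eqref{eq:cube}, this gives $-S'\geq\Tr[(B'-E)h^2]=\Tr[\one_{B\leq t}B'h^2]$.

(b) Take $X=h-A\wedge t$. For sufficiently negative $\tau$, we have $X=V-t$ if $t<\infty$, and $X\leq0$ if $t=\infty$. In both cases $S=\Tr\varphi_t(V)$. By \eqref{eq:derivatives}, $X'=Q_t+K'-B'$ and $XB'=hB'$. Hence
\[
\tfrac13(\Tr X_+^3)'=\Tr Q_tX_+^2+\Tr K'X_+^2-\Tr B'X_+^2\geq\Tr Q_tX_+^2-\Tr B'h^2 .
\]
Together with \eqref{eq:cube}, this gives $-S'\geq\Tr Q_tX_+^2$.
\end{proof}

\subsection{The matrix inequality}

\begin{thm}\label{thm:matrix}
Inequality \eqref{eq:matrix} holds for every admissible $T$ and all Hermitian matrices $V$ and $D$.
\end{thm}

\begin{proof}
Replacing $V$ by $V_+$ does not decrease the left side of \eqref{eq:matrix}. It does not change the right side, since $T\geq0$. So we may assume that $V\geq0$. With $h$ and $K$ from Lemma \ref{lem:reflection},
\[
V-T(\tau-D)=h-K-A\leq h-A .
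\]
By Lemma \ref{lem:trace}(a), Proposition \ref{prop:pointwise} and \eqref{eq:F}, for almost every $\tau$,
\[
\Tr\big(V-T(\tau-D)\big)_+^2\leq\int\Tr\big[\one_{B\leq t}B'h^2\big]\,d\omega_R(t)+\int\Tr\big[Q_t(h-A\wedge t)_+^2\big]\,d\omega_L(t).
\]
All integrands are nonnegative. We integrate in $\tau$ and apply Tonelli's theorem and Proposition \ref{prop:flux}. This bounds the left side of \eqref{eq:matrix} by
\[
\int\Tr\varphi_t(V)\,d\omega_R(t)+\int\Tr\varphi_t(V)\,d\omega_L(t),
\]
which is the right side of \eqref{eq:matrix} by \eqref{eq:classical}.
\end{proof}

\begin{prop}\label{prop:lift}
Let $T_1,\dots,T_d$ be admissible, let $\gamma\geq2$, and set
\begin{equation}\label{eq:G}
G(v)=\int_{\R^d}\Big(v-\sum_{i=1}^dT_i(p_i)\Big)_+^\gamma\,dp .
\end{equation}
For all Hermitian matrices $V,D_1,\dots,D_d$ of the same size,
\[
\int_{\R^d}\Tr\Big(V-\sum_{i=1}^dT_i(k_i-D_i)\Big)_+^\gamma\,dk\leq\Tr G(V).
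\]
\end{prop}

\begin{proof}
Let $\mathcal F$ be the class of functions $f(x)=\int(x-\lambda)_+^2\,d\mu(\lambda)$, where $\mu$ is a locally finite positive measure on $[0,\infty)$. It contains $x_+^\gamma$: take $\mu=\delta_0$ if $\gamma=2$, and a multiple of $\lambda^{\gamma-3}d\lambda$ if $\gamma>2$. Applying Theorem \ref{thm:matrix} to $W-\lambda$ and integrating in $\lambda$, we get for every Hermitian $W$ and every $f\in\mathcal F$
\[
\int_\R\Tr f\big(W-T_1(k_1-D_1)\big)\,dk_1\leq\Tr\tilde f(W),\qquad \tilde f(x)=\int_\R f\big(x-T_1(p)\big)\,dp .
\]
The function $\tilde f$ again belongs to $\mathcal F$. We take $W=V-\sum_{i\geq2}T_i(k_i-D_i)$, and then repeat the argument in the variables $k_2,\dots,k_d$.
\end{proof}

\section{Lieb--Thirring inequalities}\label{sec:LT}

\subsection{From matrices to operators}\label{subsec:transfer}
Let $T(p)=\sum_{i=1}^dT_i(p_i)$, where the $T_i$ are admissible and polynomially bounded. Fix $\gamma\geq2$, and let $G$ be the convex function \eqref{eq:G}. Let $V$ be a measurable function on $\R^d$ with values in the nonnegative $m\times m$ matrices. We use the unitary Fourier transform, and put
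\[
\mathfrak t[\psi]=\int_{\R^d}T(p)|\widehat\psi(p)|^2\,dp .
\]

\begin{lem}\label{lem:transfer}
For every orthonormal family $\psi_1,\dots,\psi_J$ in $C_c^\infty(\R^d;\C^m)$,
\begin{equation}\label{eq:trial}
\sum_{j=1}^J\big(\langle\psi_j,V\psi_j\rangle-\mathfrak t[\psi_j]\big)_+^\gamma\leq\frac1{(2\pi)^d}\int_{\R^d}\Tr G(V(x))\,dx .
\end{equation}
\end{lem}

\begin{proof}
By monotone convergence applied to $V\wedge n$, we may assume that $V$ is bounded. Choose an open cube $\Omega$ of side $\ell$ containing the supports of all the $\psi_j$. Put $q=2\pi/\ell$ and $\mathcal B=[0,q)^d$. For a finite set $\Lambda\subset\Z^d$ and $k\in\R^d$, define block matrices indexed by $\nu,\nu'\in\Lambda$:
\begin{equation}\label{eq:Floquet}
(V_\Lambda)_{\nu\nu'}=\frac1{\ell^d}\int_\Omega V(x)e^{iq(\nu'-\nu)\cdot x}\,dx,\qquad H_\Lambda(k)=V_\Lambda-\operatorname{diag}\big(T(k+q\nu)\big)_{\nu\in\Lambda}.
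\end{equation}
Let $R_\Lambda(k)=\Tr H_\Lambda(k)_+^\gamma$. Then $R_\Lambda(k+q\nu)=R_{\Lambda+\nu}(k)$. Also, $R_\Lambda$ is nondecreasing in $\Lambda$, by Lemma \ref{lem:trace}(d).

The matrix $V_\Lambda$ is the compression of $V$ to the span of the functions $e^{iq\nu\cdot x}\xi$ in $L^2(\Omega;\C^m)$, where $\nu\in\Lambda$ and $\xi\in\C^m$. An orthonormal eigenbasis $(\phi_n)$ of this compression satisfies $\sum_n\phi_n(x)\phi_n(x)^*=|\Lambda|\ell^{-d}$. Proposition \ref{prop:lift} with $D_i=\operatorname{diag}(-q\nu_i)$, followed by Jensen's inequality, gives
\[
\int_{\R^d}R_\Lambda(k)\,dk\leq\Tr G(V_\Lambda)\leq\sum_n\langle\phi_n,G(V)\phi_n\rangle=\frac{|\Lambda|}{\ell^d}\int_\Omega\Tr G(V(x))\,dx .
\]
Let $\Lambda_N=\{-N,\dots,N\}^d$. For $\nu\in\Lambda_{N'}$ we have $\Lambda_N\subset\Lambda_{N+N'}+\nu$. Consequently,
\[
|\Lambda_{N'}|\int_{\mathcal B}R_{\Lambda_N}(k)\,dk\leq\int_{\R^d}R_{\Lambda_{N+N'}}(k)\,dk\leq\frac{|\Lambda_{N+N'}|}{\ell^d}\int_\Omega\Tr G(V(x))\,dx .
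\]
Letting $N'\to\infty$, we obtain for every $N$
\begin{equation}\label{eq:cell}
\frac1{q^d}\int_{\mathcal B}R_{\Lambda_N}(k)\,dk\leq\frac1{(2\pi)^d}\int_\Omega\Tr G(V(x))\,dx .
\end{equation}

For fixed $k$, the numbers $q^{d/2}\widehat\psi_j(k+q\nu)$ are the Fourier coefficients of $e^{-ik\cdot x}\psi_j$ in $L^2(\Omega;\C^m)$. They form an orthonormal family of sequences. Their restrictions $c_j^N$ to $\Lambda_N$ therefore satisfy the hypothesis of Lemma \ref{lem:trace}(d), and
\[
\sum_j\big\langle c_j^N,H_{\Lambda_N}(k)c_j^N\big\rangle_+^\gamma\leq R_{\Lambda_N}(k).
\]
As $N\to\infty$, the $j$-th inner product tends to
\[
e_j(k)=\langle\psi_j,V\psi_j\rangle-q^d\sum_{\nu\in\Z^d}T(k+q\nu)\,|\widehat\psi_j(k+q\nu)|^2 .
\]
By Fatou's lemma, the mean of $\sum_je_j(k)_+^\gamma$ over $\mathcal B$ is at most the right side of \eqref{eq:cell}. The mean of $e_j$ over $\mathcal B$ is $\langle\psi_j,V\psi_j\rangle-\mathfrak t[\psi_j]$. Jensen's inequality now gives \eqref{eq:trial}.
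\end{proof}

\begin{thm}\label{thm:operator}
Suppose that $\Tr G(V)$ is integrable. Then $T(-i\nabla)-V$ is defined as a form sum on $L^2(\R^d;\C^m)$, and
\begin{equation}\label{eq:operator}
\Tr\big(T(-i\nabla)-V\big)_-^\gamma\leq\frac1{(2\pi)^d}\iint_{\R^d\times\R^d}\Tr\big(V(x)-T(p)\big)_+^\gamma\,dp\,dx .
\end{equation}
\end{thm}

\begin{proof}
Since $T$ is polynomially bounded, $C_c^\infty$ is a core for $\mathfrak t$. By convexity $T(2p)\geq2T(p)$, and hence $G(2v)\leq2^{\gamma+d}G(v)$. Lemma \ref{lem:transfer} for $2V$ and $J=1$ thus gives
\[
\langle\psi,V\psi\rangle\leq\tfrac12\mathfrak t[\psi]+C\|\psi\|^2 .
\]
So the form sum is closed and bounded below, and $C_c^\infty$ is a core for it.

Given $J$ and $\varepsilon>0$, there is a finite-dimensional subspace of this core whose first $J$ Rayleigh--Ritz values exceed the first $J$ min-max values of $T(-i\nabla)-V$ by at most $\varepsilon$. We apply Lemma \ref{lem:transfer} to the corresponding Ritz vectors, and let $\varepsilon\to0$ and then $J\to\infty$. This shows that the negative spectrum is discrete and proves \eqref{eq:operator}.
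\end{proof}

\subsection{Lower bounds}
We use a standard consequence of Jensen's inequality. Let $\mathcal H$ be self-adjoint and bounded below, and let $(\phi_z)$ be a measurable family of nonzero vectors in its form domain with $\int|\phi_z\rangle\langle\phi_z|\,dz\leq1$. Then for $\gamma\geq1$,
\begin{equation}\label{eq:frame}
\Tr\mathcal H_-^\gamma\geq\int\|\phi_z\|^2\left(\frac{\langle\phi_z,\mathcal H\phi_z\rangle}{\|\phi_z\|^2}\right)_-^\gamma dz .
\end{equation}

\begin{lem}\label{lem:Weyl}
The factor $(2\pi)^{-d}$ in \eqref{eq:operator} cannot be decreased, even for $m=1$.
\end{lem}

\begin{proof}
Let $V$ be the indicator function of a cube $\Omega$, and let $g\in C_c^\infty(\R^d)$ have norm one. Apply \eqref{eq:frame} to $\phi_{y,p}(x)=(2\pi)^{-d/2}e^{ip\cdot x}g(x-y)$, keeping only those $y$ for which $\phi_{y,p}$ is supported in $\Omega$. As the cube grows, we get
\[
\liminf\frac{\Tr(T(-i\nabla)-V)_-^\gamma}{|\Omega|}\geq\frac1{(2\pi)^d}\int_{\R^d}\Big(1-\int_{\R^d}T(p+\xi)|\widehat g(\xi)|^2\,d\xi\Big)_+^\gamma dp .
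\]
Replace $g$ by $r^{-d/2}g(\cdot/r)$ and let $r\to\infty$. By Fatou's lemma, the lower limit of the right side is at least $(2\pi)^{-d}G(1)$.
\end{proof}

\begin{prop}\label{prop:concave}
If $0<s<\frac12$, then $L_{2,1,s}>L^{\cl}_{2,1,s}$.
\end{prop}

\begin{proof}
Put $\alpha=2s<1$, $T(p)=|p|^\alpha$ and
\[
G(v)=\int_\R(v-|p|^\alpha)_+^2\,dp=2\pi L^{\cl}_{2,1,s}\,v_+^{2+1/\alpha}.
\]
Note that $G''(1)=4$. Suppose that $L_{2,1,s}\leq L^{\cl}_{2,1,s}$. Let $q=\frac12$ and $\Lambda=\{-4,\dots,4\}$, and consider $V_\varepsilon(x)=1+2\varepsilon\cos qx$ for $0<\varepsilon<\frac12$. Let $H_\varepsilon(k)$ be the matrix \eqref{eq:Floquet} for this potential, with $\Omega$ one period. It is tridiagonal, with diagonal entries $1-|k+q\nu|^\alpha$ and off-diagonal entries $\varepsilon$.

Let $c_j(k)$ be an orthonormal eigenbasis of $H_\varepsilon(k)$, chosen measurably in $k$, with eigenvalues $e_j(k)$. For $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi\neq0$, and for large $r$, define
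\[
\phi_{j,k}(x)=(2\pi)^{-1/2}\chi(x/r)\sum_{\nu\in\Lambda}c_j(k)_\nu\,e^{i(k+q\nu)x},\qquad 0\leq k<q .
\]
By Plancherel's theorem, $\int_0^q\sum_j|\phi_{j,k}\rangle\langle\phi_{j,k}|\,dk\leq1$. Let $\mathcal H_r=(-\partial^2)^s-V_\varepsilon\one_{[-r,r]}$. As $r\to\infty$, the Fourier transform of $\phi_{j,k}$ concentrates at the distinct points $k+q\nu$, and
\[
\frac{\|\phi_{j,k}\|^2}r\to\frac{\|\chi\|^2}{2\pi},\qquad \frac{\langle\phi_{j,k},\mathcal H_r\phi_{j,k}\rangle}{\|\phi_{j,k}\|^2}\to-e_j(k).
\]
We combine \eqref{eq:frame} with the assumed upper bound for $\Tr(\mathcal H_r)_-^2$ and divide by $r$. Then we let $r\to\infty$, using Fatou's lemma, and finally let $\|\chi\|^2\to2$. The result is
\begin{equation}\label{eq:upper}
\int_0^q\Tr H_\varepsilon(k)_+^2\,dk\leq\frac q{2\pi}\int_0^{2\pi/q}G(V_\varepsilon(x))\,dx=G(1)+4\varepsilon^2+o(\varepsilon^2).
\end{equation}

We now expand the left side, which equals $G(1)$ at $\varepsilon=0$. For $p\in\R$, let $\kappa(p)$ be the Lebesgue measure of the set of $\theta\in(0,1)$ such that
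\begin{equation}\label{eq:set}
(1-\theta)|p|^\alpha+\theta|p+q|^\alpha<1 .
\end{equation}
Then $2\kappa(p)$ is the divided difference of $x\mapsto2x_+$ at the points $1-|p|^\alpha$ and $1-|p+q|^\alpha$. For almost every $k$ the matrix $H_0(k)$ is invertible, and second order perturbation theory gives
\[
\Tr H_\varepsilon(k)_+^2-\Tr H_0(k)_+^2=2\varepsilon^2\sum_{\nu=-4}^3\kappa(k+q\nu)+o(\varepsilon^2).
\]
This difference is nonnegative by Lemma \ref{lem:trace}(d). Hence Fatou's lemma and \eqref{eq:upper} imply
\begin{equation}\label{eq:kappa}
\int_{-2}^2\kappa(p)\,dp\leq2 .
\end{equation}

Fix $\theta\in(0,1)$ and put $z=p+\theta q$. If $q\leq|z|\leq1$, then $p$ and $p+q$ lie on the same side of the origin, and by strict concavity the left side of \eqref{eq:set} is less than $|z|^\alpha\leq1$. If $|z|<q$, then $|p|<1$ and $|p+q|<1$, so \eqref{eq:set} holds again. Thus the open set of those $p\in(-2,2)$ which satisfy \eqref{eq:set} contains the closed interval $[-1-\theta q,1-\theta q]$. Its measure is therefore greater than $2$. Integrating in $\theta$ contradicts \eqref{eq:kappa}.
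\end{proof}

\subsection{Optimal constants and examples}

\begin{thm}\label{thm:constants}
We have $L_{\gamma,1,s}=L^{\cl}_{\gamma,1,s}$ for all $s\geq\frac12$ and $\gamma\geq2$, and the same constant is optimal for matrix-valued potentials of any size. Moreover, $L_{2,1,s}=L^{\cl}_{2,1,s}$ if and only if $s\geq\frac12$.
\end{thm}

\begin{proof}
For $s\geq\frac12$, the symbol $|p|^{2s}$ is admissible by Example \ref{ex:power}, and $G(v)=2\pi L^{\cl}_{\gamma,1,s}v_+^{\gamma+1/(2s)}$. The first assertion follows from Theorem \ref{thm:operator} and Lemma \ref{lem:Weyl}. The second then follows from Proposition \ref{prop:concave}. The explicit values in Theorem \ref{thm:intro-1} are obtained by evaluating a Beta integral.
\end{proof}

\begin{ex}
Let $s_1,\dots,s_d\geq\frac12$ and $\gamma\geq2$, and put $\beta=\sum_i\frac1{2s_i}$. Theorem \ref{thm:operator} gives
\[
\Tr\Big(\sum_{i=1}^d(-\partial_i^2)^{s_i}-V\Big)_-^\gamma\leq\frac{\Gamma(\gamma+1)\prod_i\Gamma(1+\frac1{2s_i})}{\pi^d\,\Gamma(\gamma+1+\beta)}\int_{\R^d}\Tr V^{\gamma+\beta}\,dx ,
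\]
and the constant is optimal by Lemma \ref{lem:Weyl}.
\end{ex}

\begin{ex}
The hypothesis $\gamma\geq2$ cannot be weakened uniformly in $s\geq\frac12$. Let $s=\frac12$, so that $L_{2,1,1/2}=\frac1{3\pi}$. The Benjamin--Ono soliton $V(x)=2/(1+x^2)$ satisfies $(-\partial^2)^{1/2}V-V^2=-V$ and $\int V^3=3\pi$. Hence equality holds in \eqref{eq:LT} for $\gamma=2$, and $-1$ is the only negative eigenvalue.

Suppose that the semiclassical bound held for some $\gamma<2$. Integrating it for the potentials $(V-\lambda)_+$ against $\lambda^{1-\gamma}d\lambda$, as in \cite{AL78}, gives the bound for the exponent $2$. Equality there would force equality for almost every $\lambda>0$. This fails for $1<\lambda<2$, since there is no eigenvalue below $-\lambda$ while $(V-\lambda)_+\neq0$.
\end{ex}

\begin{rem}
We do not know whether \eqref{eq:matrix} holds for every convex symbol. For instance, $\sqrt{1+p^2}-1$ does not satisfy condition (ii) of Definition \ref{def:admissible}.
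\end{rem}

\end{document}
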